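\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{NoCon}{Notation and Conventions}
\newtheorem*{Out}{Outline of this paper}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\NEbar}{\overline{NE}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\QB}{\mathbb{Q}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\TC}{\mathcal{T}}

\title[The maximal Picard number and smooth blowdowns]{The maximal Picard number of Fano manifolds whose birational extremal contractions are smooth blowdowns}
\author{Claude}
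\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Products of del Pezzo surfaces of degree one are expected to have the largest Picard number among Fano manifolds of a given even dimension.
We prove this, together with its odd-dimensional counterpart, for Fano manifolds whose birational elementary contractions are all smooth blowdowns.
In dimension $n$ the bound is $9n/2$ for $n$ even and $(9n-7)/2$ for $n$ odd, and we determine when equality holds.
No assumption is made on contractions of fiber type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties in this paper are defined over $\CB$.

\subsection{The maximal Picard number of a Fano manifold}

Fano manifolds of dimension $n$ form a bounded family \cite{KMM92}, so their Picard numbers are bounded.
Set
\[
 b(n)\coloneqq
 \begin{cases}
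  9n/2 & \text{if $n$ is even},\\
  (9n-7)/2 & \text{if $n$ is odd}.
 \end{cases}
\]
This is the Picard number of a product of $\lfloor n/2\rfloor$ del Pezzo surfaces of degree one, with an extra factor $\PB^1$ if $n$ is odd.
A long-standing conjecture asserts that these products are extremal in even dimension; see \cite{Deb03} and \cite[Remark 12]{AN14}.

The inequality $\rho(X)\le b(n)$ holds for $n=3$ by the classification of Mori and Mukai \cite{MM81}, and for $n=4$ by work of Casagrande \cite{Cas24,Cas25}.
In arbitrary dimension, linear bounds are known for several classes that do not contain the expected extremal examples.
Toric Fano manifolds satisfy $\rho\le2n$ \cite{Cas06}, and so do Gorenstein toric Fano varieties \cite{HN26}.
One has $\rho\le n$ if all elementary contractions are of fiber type \cite{Wis91}.
The generalized Mukai inequality, proved in the preprint \cite{OAI26}, gives $\rho\le n$ if the pseudoindex is at least two, but says nothing in pseudoindex one.

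Recent attempts to construct non-product examples with large Picard number use successive blowups.
Masamura and Yoshida \cite{MY26} blow up a product of del Pezzo surfaces twice, and obtain weak Fano fourfolds with a small contraction and Picard number up to $10$.
They ask for Fano examples.
Secci \cite{Sec26} and Masamura \cite{Mas26} have since found new Fano fourfolds by blowing up planes in cubics and quadrics.

Our main result proves the conjectured bound in every dimension, for a class that contains the expected extremal examples.
By a \emph{smooth blowdown} we mean a morphism which is the blowup of a smooth projective variety along a smooth center.

\begin{thm}\label{thm:main}
Let $X$ be a Fano manifold of dimension $n$.
Assume that every birational elementary contraction of $X$ is a smooth blowdown.
Then the following hold:
\begin{enumerate}
 \item $\rho(X)\le b(n)$.
 \item Equality holds if and only if $X$ is a product of del Pezzo surfaces of degree one, times $\PB^1$ if $n$ is odd.
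\end{enumerate}
\end{thm}

The centers may have any codimension, different extremal rays may have the same exceptional divisor, and contractions of fiber type are arbitrary.
By \cite{And85,Wis91}, the assumption holds in particular if the fibers of the birational elementary contractions of $X$ have dimension at most one.

We do not settle the conjecture for all Fano manifolds.
Theorem \ref{thm:main} shows that a counterexample must have a small contraction, or a divisorial elementary contraction that is not a smooth blowdown.
A variety built by smooth blowups can have such a contraction, as the construction in \cite{MY26} shows.

\subsection{A bound without the Fano assumption}

The inequality uses the Fano assumption only through the cone theorem and the base point free theorem.

\begin{thm}\label{thm:general}
Let $X$ be a smooth projective variety of dimension $n$.
Assume that
\begin{itemize}
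 \item $\NEbar(X)$ is rational polyhedral,
 \item every nef divisor on $X$ is semiample, and
 \item every birational elementary contraction of $X$ is a smooth blowdown.
\end{itemize}
Then $\rho(X)\le b(n)$.
\end{thm}

The proof is by induction on the dimension.
Starting from one smooth blowdown, we construct a face $F$ of the cone of curves that contracts an exceptional divisor to a set $Z$ with $\dim F<2(n-\dim Z)$.
Suppose that $Z$ is not finite.
Then either the extremal rays of the target survive on a component of $Z$, or there is a fibration such that the induction applies to both its base and its general fiber.
The case where $Z$ is finite is treated directly.
The number $9$ comes from a computation on surfaces.
The targets that appear along the way are singular, so we run the induction on pairs consisting of a smooth variety and a subspace of its Picard group.

Several ideas come from earlier work.
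Passing to the image of an exceptional divisor in order to find a del Pezzo surface is suggested by Casagrande's treatment of fourfolds \cite{Cas24}.
The oriented graph of divisorial extremal rays appears in Nikulin's diagram method for threefolds \cite{Nik93,Nik03}.
Lemma \ref{lem:rankone} adapts a result of Tsukioka \cite[Proposition 5]{Tsu06}.
For the equality case we use Casagrande's theorem on the Lefschetz defect \cite{Cas12}.

\begin{Out}
Section \ref{sec:prelim} introduces the pairs on which the induction runs.
Section \ref{sec:surface} treats dimension two.
In Section \ref{sec:reduction} we construct the face $F$ and prove the alternative described above.
Section \ref{sec:points} deals with divisors contracted to points.
Theorems \ref{thm:main} and \ref{thm:general} are proved in Section \ref{sec:proof}.
\end{Out}

\begin{NoCon}\leavevmode
\begin{itemize}
 \item Varieties and curves are irreducible.
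 \item The center of a smooth blowdown is nonempty and of pure codimension at least two, but may be disconnected. A \emph{line} is a line in one of the nontrivial fibers.
 \item $\langle\,\cdots\rangle$ denotes the linear span.
 \item A \emph{ray} of a polyhedral cone is an extremal ray. The zero cone and the whole cone count as faces. A \emph{proper} face is one different from the whole cone.
 \item A \emph{successor} of a face $F$ of a cone $C$ is a face $F'\supseteq F$ with $\dim F'=\dim F+1$. The successors correspond to the rays of the image of $C$ modulo $\langle F\rangle$.
\end{itemize}
\end{NoCon}

\section{Preliminaries}\label{sec:prelim}

\subsection{Systems}

\begin{setup}\label{setup:system}
Let $\Sigma$ be a smooth projective variety, and let $V\subseteq\Pic(\Sigma)\otimes\QB$ be a subspace.
Every curve on $\Sigma$ has a \emph{class} in $V_\RB^*$.
Let $C$ be the closed convex cone generated by these classes.
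We assume:
\begin{itemize}
 \item[(S1)] $V$ maps injectively to $N^1(\Sigma)$, the cone $C$ is rational polyhedral and strictly convex, and every nef element of $V$ is semiample.
\end{itemize}
A \emph{supporting class} of a face $F$ of $C$ is a nef element $L\in V$ with $L^\perp\cap C=F$.
It defines a surjective morphism $\varphi_F\colon\Sigma\to Y_F$ with connected fibers onto a normal projective variety.
This morphism contracts exactly the curves with class in $F$.
We write $\varphi_0\colon\Sigma\to Y_0$ for the zero face, and set
\[
 d\coloneqq\dim Y_0,\qquad r\coloneqq\dim V.
\]
We assume moreover:
\begin{itemize}
 \item[(S2)] Every ray $R$ of $C$ is of one of the following two kinds.
 It is a \emph{fibering ray} if $\dim Y_R<d$.
 It is a \emph{blowup ray} if it comes with a smooth blowdown $\psi_R$ of $\Sigma$ whose exceptional divisor $E_R$ lies in $V$ and whose lines have class in $R$.
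\end{itemize}
The lines of a blowup ray $R$ all have the same class $\beta_R$, which is determined by $E_R\cdot\beta_R=-1$.
Our last assumption is:
\begin{itemize}
 \item[(S3)] If $E_R\ne E_{R'}$, then $E_R\cdot\beta_{R'}\ge0$.
\end{itemize}
We call $(\Sigma,V)$ a \emph{system} of \emph{dimension} $d$ and \emph{rank} $r$.
The divisors $E_R$ are its \emph{exceptional divisors}.
\end{setup}

Exceptional divisors are smooth, possibly disconnected, and the numbers $E_R\cdot\beta_{R'}$ are integers.
Distinct exceptional divisors have no common component, since a line in a common component would have degree $-1$ on both.

The subspace $F^\perp\subseteq V$ is spanned by supporting classes of $F$, so its elements are pulled back from $Y_F$.
Hence an effective divisor in $F^\perp$ is the pullback of an effective $\QB$-Cartier divisor on $Y_F$.
In particular, every effective divisor in $V$ comes from $Y_0$.
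If $R$ is a fibering ray, then every point of $Y_0$ lies on the image of a curve with nonzero class in $R$.
Thus effective divisors in $V$ are nonnegative on fibering rays, and the two cases in (S2) exclude each other.

A closed subset of $\Sigma$ is \emph{horizontal} for $F$ if it maps onto $Y_F$, and \emph{vertical} otherwise.
A class $\gamma\in C$ is \emph{mobile} if $E\cdot\gamma\ge0$ for every exceptional divisor $E$.
For example, by integrality, $\beta_R+\beta_{R'}$ is mobile if $E_R\cdot\beta_{R'}>0$ and $E_{R'}\cdot\beta_R>0$.

We often use that a curve which meets an effective divisor, and has nonpositive degree on it, lies in its support.

\begin{lem}\label{lem:basic}
In Setup \ref{setup:system}, let $F$ be a face and let $D\in V$ be an effective $\QB$-divisor.
\begin{enumerate}
 \item Let $R\subseteq F$ be a ray with $D\cdot R>0$.
 If $R$ is fibering, then $D$ is horizontal for $F$.
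 Otherwise $\varphi_F(E_R)=\varphi_F(E_R\cap D)$.
 \item Suppose that $D\cdot\beta_R>0$, and let $\Gamma\subseteq E_R$ be a curve not contracted by $\psi_R$.
 Then there is a curve $\Gamma'\subseteq D\cap\psi_R^{-1}(\psi_R(\Gamma))$ with $[\Gamma]\in\langle[\Gamma'],\beta_R\rangle$.
 \item Let $\TC$ be a set of exceptional divisors.
 There is a nonnegative combination $N$ of members of $\TC$ such that $(D-N)\cdot\beta_R\ge0$ whenever $E_R\in\TC$.
 If $\TC$ consists of all exceptional divisors, then $D-N$ can be taken nef.
 \item Suppose that $D$ is vertical for $F$, and let $L$ be a supporting class of $F$.
 Then $L-\varepsilon D$ is effective for some $\varepsilon>0$, and $D\cdot\gamma=0$ for every mobile $\gamma\in F$.
 \item Let $\SC$ be a nonempty set of exceptional divisors that are vertical for $F$.
 Suppose that $E_R\in\SC$ for every blowup ray $R\subseteq F$ that is positive on a member of $\SC$.
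 Then some combination $N_\SC$ of all members of $\SC$, with positive coefficients, is nonpositive on $F$.
 Moreover, $\Supp N_\SC$ is a union of fibers of $\varphi_F$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the divisor $D$ meets every fiber of $\varphi_R$, respectively every line of $R$.

For (2), the pullback of $E_R$ to the normalization of $\psi_R(\Gamma)$ is a projective bundle over a curve.
It has Picard number two, and the preimage of $D$ contains a curve dominating the base.

For (3), subtract from $D$ the largest multiple of each $E\in\TC$ that keeps it effective.
The remainder omits a component of $E$, and that component is covered by the lines of any ray $R$ with $E_R=E$.
The remainder is also nonnegative on fibering rays.

For (4), the class $L$ is the pullback of an ample class on $Y_F$, and a multiple of that class has a member containing $\varphi_F(D)$.
By (3), a mobile class is nonnegative on every effective element of $V$.
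Hence $0=L\cdot\gamma\ge\varepsilon D\cdot\gamma\ge0$.

For (5), use (4) and (3) to write $L=P+N$.
Here $P$ is nef, and $N$ is a nonnegative combination of exceptional divisors in which every member of $\SC$ appears.
Then $N$ is nonpositive on $F$.
Let $N_\SC$ be the part of $N$ supported on $\SC$, and let $R\subseteq F$ be a ray.
If $R$ is a blowup ray with $E_R\in\SC$, then $N_\SC\cdot\beta_R\le N\cdot\beta_R\le0$.
Otherwise $N_\SC\cdot R=0$, by (1) and the assumption.
Thus every curve contracted by $\varphi_F$ that meets $\Supp N_\SC$ lies in it.
The last assertion follows because the fibers are connected.
\end{proof}

\subsection{Constructions of new systems}

\begin{lem}\label{lem:restriction}
Let $F$ be a face.
Let $D$ be either $\Sigma$ or a component of an exceptional divisor $E$.
Assume that each successor $F'$ of $F$ satisfies one of the following:
\begin{itemize}
 \item[(i)] $\dim\varphi_{F'}(D)<\dim\varphi_F(D)$;
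 \item[(ii)] $F'$ contains a blowup ray $R$ with $E_R\in F^\perp$ and $E_R\cap D\ne\emptyset$, and with $E\cdot\beta_R=0$ if $D\ne\Sigma$.
\end{itemize}
Then $(D,F^\perp|_D)$ is a system of dimension $\dim\varphi_F(D)$ and rank $r-\dim F$.
Its exceptional divisors are the restrictions of the divisors $E_R$ in \textup{(ii)}.
\end{lem}

\begin{proof}
In both cases $D$ contains a curve with class in $F'\setminus F$.
Thus the curves in $D$ generate the whole image of $C$ modulo $\langle F\rangle$.
An element of $F^\perp$ is therefore nef, or numerically trivial, on $D$ if and only if it is so on $\Sigma$.
This gives (S1), and a successor as in (i) gives a fibering ray.

It remains to consider (ii) when $D\ne\Sigma$.
Each component of $E$ is nonnegative on the lines of $R$, so $D$ has degree zero on all of them.
Hence $D=\psi_R^*\bar D$ for the prime divisor $\bar D\coloneqq\psi_R(D)$.
Let $p$ be a point of $\bar D$ on the center.
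Choose local coordinates $(x,y)$ at $p$ in which the center is $y=0$, and let $h$ be a local equation of $\bar D$.

In a chart $y=u\cdot(1,v)$ of the blowup, the differential of $\psi_R^*h$ along $\psi_R^{-1}(p)$ is
\[
 d_xh(p)+\ell(1,v)\,du,\qquad \ell\coloneqq d_yh(p).
\]
The linear form $\ell$ vanishes somewhere on the projective space $\psi_R^{-1}(p)$.
Since $D$ is smooth, we get $d_xh(p)\ne0$.
So $\bar D$ is smooth and transverse to the center.
Therefore $\psi_R|_D$ is a smooth blowdown with exceptional divisor $E_R|_D$.
This proves (S2), and (S3) is inherited from $\Sigma$.
\end{proof}

\begin{lem}\label{lem:splitting}
Let $G$ be a face such that every exceptional divisor not in $G^\perp$ is horizontal for $G$.
Let $\Phi$ be a general fiber of $\varphi_G$.
Then
\begin{enumerate}
 \item $(\Sigma,G^\perp)$ is a system of dimension $\dim Y_G$ and rank $r-\dim G$, and
 \item $(\Phi,V|_\Phi)$ is a system of dimension $d-\dim Y_G$ and rank $\dim G$.
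\end{enumerate}
\end{lem}

\begin{proof}
Let $G'$ be a successor of $G$, and let $R\subseteq G'$ be a ray not in $G$.
If $R$ is fibering or $E_R$ is horizontal, then $Y_G$ is covered by curves contracted in $Y_{G'}$.
Otherwise $E_R\in G^\perp$.
So (1) follows from Lemma \ref{lem:restriction} with $D=\Sigma$.

The fiber $\Phi$ is a smooth variety, and $G^\perp$ restricts to zero on it.
Let $R\subseteq G$ be a ray.
If $R$ is fibering, then $\dim\varphi_R(\Phi)<\dim\varphi_0(\Phi)$.
If $R$ is a blowup ray, then $\varphi_G$ factors through $\psi_R$, and the center of $\psi_R$ dominates $Y_G$.
By generic smoothness, $\psi_R|_\Phi$ is then a smooth blowdown with exceptional divisor $E_R|_\Phi$.
In particular, the curves in $\Phi$ generate $G$.
An element of $V$ that is nonnegative on $G$ becomes nef after adding a large multiple of a supporting class of $G$, so it is semiample on $\Phi$.
This proves (2).
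\end{proof}

\section{Systems of dimension two}\label{sec:surface}

A system of dimension $d\le1$ has rank $d$.
In dimension two the surface $Y_0$ may be singular, and $V$ may be smaller than its Picard group.
We replace the anticanonical class of a del Pezzo surface by a suitable element of $V$.

\begin{prop}\label{prop:surface}
A system of dimension two has rank at most $9$.
\end{prop}

\begin{proof}
We may assume that $r\ge3$.
Then there is no fibering ray, since such a ray $R$ would satisfy $\dim R^\perp\le1$.

The intersection form $(\ ,\ )$ of the normal surface $Y_0$ has signature $(1,r-1)$ on $V$, by the Hodge index theorem.
We use it to identify $V_\RB^*$ with $V_\RB$.
For a ray $R$, the divisor $E_R$ is contracted to points by $\varphi_R$, so it is orthogonal to $R^\perp$.
Hence
\[
 E_R=c_R\beta_R,\qquad c_R=-(E_R,E_R)>0.
\]

\begin{claim}\label{claim:A}
There is $A\in V$ with $A\cdot\beta_R=1$ for every ray $R$.
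\end{claim}

\begin{proof}[Proof of Claim \ref{claim:A}]
Let $\Phi$ be a general fiber of $\varphi_0$, and set $\nu\coloneqq\dim\Phi$.
For an ample divisor $H$ on $\Sigma$, define a linear form on $V$ by
\[
 \lambda_H(D)\coloneqq\frac{H^{\nu+1}\cdot D}{(\nu+1)\,H^\nu\cdot\Phi}.
\]
Fix a ray $R$ and $L\in V$ with $L\cdot\beta_R=1$.
The nontrivial fibers of $\psi_R$ map finitely to curves in $Y_0$.
So each component $E^j$ of $E_R$ is a $\PB^1$-bundle, with fiber $\ell_j$, over a variety of dimension $\nu$.
Since $\varphi_0$ has connected fibers, $E^j$ is the pullback of a $\QB$-Cartier divisor $\bar E^j$ on $Y_0$.

The restriction of $H-(H\cdot\ell_j)L$ to $E^j$ comes from the base of this bundle, so its $(\nu+1)$-st power vanishes.
Moreover $L^2\cdot E^j\equiv0$.
Therefore
\[
 H^{\nu+1}\cdot E^j=(\nu+1)(H\cdot\ell_j)\,H^\nu\cdot L\cdot E^j
 =(\nu+1)(H\cdot\ell_j)(L,\bar E^j)\,H^\nu\cdot\Phi.
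\]
Thus $\lambda_H(E_R)=\sum_j(H\cdot\ell_j)(L,\bar E^j)$.
Choose $H$ so that $H-K_\Sigma$ is also ample, and let $A\in V$ represent $\lambda_{H-K_\Sigma}-\lambda_H$.
Since $-K_\Sigma\cdot\ell_j=1$, we obtain $(A,E_R)=(L,E_R)=c_R$.
\end{proof}

The class $A$ is ample on $Y_0$, so $(A,A)>0$.

Suppose that a nef class $M\ne0$ vanishes on two distinct rays $R,R'$ that are not orthogonal.
The form is negative semidefinite on $M^\perp$, and the Gram determinant of $E_R,E_{R'}$ is
\[
 c_Rc_{R'}\bigl(1-(E_R\cdot\beta_{R'})(E_{R'}\cdot\beta_R)\bigr).
\]
By integrality this determinant is zero, and we get
\begin{equation}\label{eq:conic}
 \begin{gathered}
 E_R\cdot\beta_{R'}=E_{R'}\cdot\beta_R=1,\qquad c_R=c_{R'},\\
 (M,M)=0,\qquad \beta_R+\beta_{R'}\in\RB_{>0}M.
 \end{gathered}
\end{equation}

Choose a maximal set of pairwise orthogonal rays, with data $E_i,\beta_i,c_i$ for $1\le i\le m$.
Let $U\subseteq V_\RB$ be their orthogonal complement.
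The class $B\coloneqq A+\sum_iE_i$ lies in $U$ and is positive on all other rays.
From $(A,A)>0$ we get
\begin{equation}\label{eq:sum}
 \sum_{i=1}^mc_i<(B,B).
\end{equation}
A class on the boundary of the cone of nef classes in $U$ vanishes on a further ray.
By maximality and \eqref{eq:conic}, it is isotropic.
There is no isotropic plane, so $\dim U\le2$.

\smallskip
\emph{Case 1: $\dim U=1$.}
Fix $i$, and let $t>0$ be the largest number such that $M\coloneqq B-tE_i$ is nef.
Then $M$ vanishes on a further ray, with data $E',\beta'$, such that $a\coloneqq E_i\cdot\beta'\ge1$.
We have
\[
 ta=B\cdot\beta'=1+a+\sum_{j\ne i}E_j\cdot\beta'.
\]

Suppose that $E_j\cdot\beta'>0$ for some $j\ne i$.
By \eqref{eq:conic}, this number is $1$, the class $M$ is isotropic, and $\beta_j+\beta'$ is proportional to $M$.
The last property gives $E_l\cdot\beta'=0$ for $l\ne i,j$.
Hence $t=1+2/a\le3$, and $(B,B)=t^2c_i\le9c_i$.

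Otherwise $t=1+1/a$, and $E'=xB-a'E_i$ with $x>0$ and $a'\coloneqq E'\cdot\beta_i$.
The equation $E'\cdot\beta'=-1$ gives $x=(aa'-1)/(1+a)$, so $aa'\ge2$.
The equation $(E',M)=0$ then gives
\[
 \frac{(B,B)}{c_i}=\frac{a't}{x}=\frac{aa'}{aa'-1}\Bigl(1+\frac1a\Bigr)^2\le8.
\]
Thus $c_i\ge(B,B)/9$ for every $i$.
By \eqref{eq:sum}, $m\le8$, and so $r\le9$.

\smallskip
\emph{Case 2: $\dim U=2$.}
By \eqref{eq:conic}, the nef cone of $U$ is spanned by isotropic classes $\alpha_1,\alpha_2$, each of which is the sum of the classes of two lines.
Thus $B\cdot\alpha_1=B\cdot\alpha_2=2$, and hence $(B,B)=8/(\alpha_1,\alpha_2)$.

Fix $i$.
The divisor $E_i$ is vertical for the face $\alpha_1^\perp\cap C$.
By Lemma \ref{lem:basic}(3) and (4), we can write $\alpha_1=P+N$, where $P$ is nef and $N$ is a nonnegative combination of exceptional divisors involving $E_i$.
All summands are orthogonal to $\alpha_1$.
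So $P$ is a multiple of $\alpha_1$, and $N\cdot\beta_i=0$.
Hence some exceptional divisor $E'$ in $N$ is positive on $\beta_i$.
By \eqref{eq:conic} and a comparison of $A$-degrees, $E_i+E'=c_i\alpha_1$.
Therefore
\[
 c_i(\alpha_1,\alpha_2)=(E_i+E')\cdot\alpha_2
\]
is a positive integer, and $c_i\ge(B,B)/8$.
By \eqref{eq:sum}, $m\le7$, and again $r\le9$.
\end{proof}

\section{Reduction to smaller dimension}\label{sec:reduction}

Throughout this section, $(\Sigma,V)$ is a system of dimension $d$.

\subsection{Choice of a center}

We would like to restrict the system to the image of an exceptional divisor $E$.
A ray that is positive on $E$ need not survive there.
We contract such rays as well, and show that their number is controlled by the drop in the dimension of the image.

\begin{prop}\label{prop:center}
Let $R_1$ be a blowup ray.
There are a face $F\supseteq R_1$, an exceptional divisor $E\notin F^\perp$, and an integer $s\ge1$ such that the following hold for $Z\coloneqq\varphi_F(E)$.
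\begin{enumerate}
 \item $Z\subseteq\varphi_F(E')$ for every exceptional divisor $E'\notin F^\perp$.
 \item $\dim Z\le d-s-1$.
 \item If $Z=Y_F$, then $\dim F\le2s+1$.
 If $Z\ne Y_F$, then $\dim F\le2s$, and every successor $F'$ of $F$ satisfies one of the following:
 \begin{itemize}
  \item[(a)] $\dim\varphi_{F'}(E)<\dim Z$;
  \item[(b)] $F'$ contains a blowup ray $R$ with $E_R\in F^\perp$ and $E\cdot\beta_R=0$.
 \end{itemize}
 \item If $s=1$, then $E=E_{R_1}$, and $\dim Z=\dim\varphi_{R_1}(E)$ unless $Z=Y_F$.
 If $s\ge2$, there is a blowup ray $R$, lying in a proper face together with $R_1$, such that
 \[
  E_{R_1}\cdot\beta_R>0,\qquad E_R\cdot\beta_{R_1}=0.
 \]
\end{enumerate}
\end{prop}

\begin{proof}
We start with $F=R_1$, $E=E_{R_1}$ and $s=1$.
Then (2) holds, since $\varphi_0(E)$ is a divisor covered by curves that are contracted in $Y_{R_1}$.
We enlarge $F$ by adding one ray at a time.
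We call $R_1$ and the added rays \emph{chosen}; they span $\langle F\rangle$.

Define an oriented graph on the set of exceptional divisors.
For each chosen blowup ray $R$ and each $E'$ with $E'\cdot\beta_R>0$, draw an arrow $E_R\to E'$ labelled by $R$.
By Lemma \ref{lem:basic}(1), such an arrow implies $\varphi_F(E_R)\subseteq\varphi_F(E')$.
We will ensure that the divisor of every chosen blowup ray can be reached from $E$ by a path, possibly of length zero.
Until the last step, all chosen rays will be blowup rays.
Every exceptional divisor outside $F^\perp$ can then be reached from $E$, which gives (1).

Call a chosen ray \emph{cyclic} if it labels an arrow in a closed walk, and \emph{acyclic} otherwise.
The sum of the classes $\beta_R$ over the arrows of a closed walk is mobile.
Indeed, each arrow leaving a vertex $E'$ contributes $-1$ to the degree of $E'$, the preceding arrow contributes at least $1$, and all other contributions are nonnegative.

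We stop if $Z=Y_F$, or if every successor satisfies (a) or (b).
Otherwise let $F'$ be a successor satisfying neither, and choose a ray $R\subseteq F'$ not in $F$.
Since (a) fails, $Z$ is not a union of curves contracted in $Y_{F'}$.
We replace $F$ by $F'$, according to the following three cases.

\smallskip
\emph{Case 1: $R$ is fibering.}
If $E\cdot R=0$, then $Z$ is a union of images of curves with nonzero class in $R$, which is excluded.
So $E\cdot R>0$, and $E$ is horizontal for $F'$.
So is every exceptional divisor outside $F'^\perp$, since it lies outside $F^\perp$ or is positive on $R$.
This is the last step.

\smallskip
\emph{Case 2: $R$ is a blowup ray and $E_R\in F^\perp$.}
Since (b) fails, $E\cdot\beta_R>0$.
The divisor $E_R$ is the pullback of a divisor on $Y_F$.
The latter contains no component of $Z$, because $E_R$ contains no component of $E$.
Hence
\[
 \dim\varphi_{F'}(E_R)=\dim\varphi_{F'}(E_R\cap E)\le\dim\varphi_F(E_R\cap E)<\dim Z.
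\]
We replace $E$ by $E_R$ and $s$ by $s+1$.
This preserves (2) and the reachability condition.
The face $F'$ is proper: otherwise $F^\perp$ would be spanned by a nef class, and its effective element $E_R$ could not be negative on $R$.
The first step of this kind provides the ray required in (4).

\smallskip
\emph{Case 3: $R$ is a blowup ray and $E_R\notin F^\perp$.}
We keep $E$ and $s$.
The dimension of $Z$ does not change, since (a) fails.
Consider the graph before $R$ is added.
Fix a path from $E$ to $E_R$, and let $\SC$ be the set of vertices from which $E$ can be reached.
Every member of $\SC$ is mapped into $Z$ by $\varphi_F$.

We have $E_R\notin\SC$, since otherwise $Z=\varphi_F(E_R)$ would be a union of images of lines of $R$.
We next show that $R$ is positive on some member of $\SC$.
A line of a previously chosen ray that meets a member $E'$ of $\SC$ lies in $\bigcup\SC$: either it has nonpositive degree on $E'$, or its own exceptional divisor belongs to $\SC$.
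Start at any point of $E$ and follow the fixed path, moving along a line for each arrow.
We arrive at a point of $E_R\cap\bigcup\SC$ in the same fiber of $\varphi_F$.
If $R$ were trivial on all members of $\SC$, a line of $R$ through this point would lie in $\bigcup\SC$.
Then $Z$ would again be a union of images of lines of $R$, a contradiction.

So after $R$ is added, the fixed path extends to a closed walk through $E$, and $R$ is cyclic.
The path leaves $\SC$ by an arrow $E'\to E''$ with $E'\in\SC$ and $E''\notin\SC$.
Let $R'$ be the label of this arrow.
Suppose that $R'$ was already cyclic, and let $\gamma\in F$ be the mobile class of an old closed walk using $R'$.
This walk passes through $E'$, so all its vertices lie in $\SC$.
Hence $E''\cdot\gamma>0$, and $E''$ is horizontal for $F$ by Lemma \ref{lem:basic}(4).
In the new graph there is a path from $E''$ to $E$.
So $E$ is horizontal for $F'$, and the procedure ends.
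In all other instances of Case 3, the number of acyclic chosen rays decreases.

\smallskip
Only the initial step and the steps in Case 2 can create an acyclic ray, and there are $s$ of these steps.
So there are at most $s$ other steps, apart from a possible last one that ends with $Z=Y_F$.
This gives the bounds in (3).
\end{proof}

\subsection{Restriction or fibration}

In the situation of Proposition \ref{prop:center}, assume that $Z\ne Y_F$.
Fix a component $D$ of $E$ with $\dim\varphi_F(D)=\dim Z$.
A successor of type (b) determines the divisor $E_R$, as the only exceptional divisor in $F^\perp$ that is negative on it.
We call $E_R$ the \emph{divisor of} this successor.
It is \emph{remote} if it is disjoint from $D$.

\begin{prop}\label{prop:alternative}
With this notation, the following hold.
\begin{enumerate}
 \item If there is no remote divisor, then $(D,F^\perp|_D)$ is a system of dimension $\dim Z$ and rank $r-\dim F$.
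 \item If there is a remote divisor, then there is a face $G\supseteq F$ with $\dim Y_G=\dim Z$ such that every exceptional divisor outside $G^\perp$ is horizontal for $G$.
 Moreover, every class in $G\setminus F$ has nonzero degree on some remote divisor.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is Lemma \ref{lem:restriction}.
We prove (2).

Let $G\supseteq F$ be a face, and let $\TC$ be a nonempty set of remote divisors.
Call $(G,\TC)$ \emph{admissible} if
\begin{itemize}
 \item the members of $\TC$ are horizontal for $G$, and
 \item every successor $F'\subseteq G$ on which some member of $\TC$ is nonzero has type (b), and its divisor belongs to $\TC$.
\end{itemize}
A successor of type (a), or of type (b) with a divisor meeting $D$, contains the class of a curve in $D$ that is not contracted by $\varphi_F$.
Remote divisors vanish on such a successor.
So $C$, together with the set of all remote divisors, is admissible.

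Choose an admissible pair with $G$ minimal, and then with $\TC$ minimal.
A member of $\TC$ is horizontal, so it is nonzero on some successor in $G$.
If it were not itself the divisor of a successor in $G$, we could remove it from $\TC$.
So each $T\in\TC$ equals $E_{R_T}$ for a ray $R_T\subseteq G$.
We write $\beta_T$ for the class of its lines.
Fix a supporting class $H$ of $F$.

\begin{claim}\label{claim:separate}
On $G$, the class $H$ agrees with a linear combination of members of $\TC$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:separate}]
Let $\lambda\in G$ be the class of a general complete intersection curve in a general fiber of $\varphi_G$.
Then $T\cdot\lambda>0$ for all $T\in\TC$.
Consider the rational polyhedron
\[
 Q\coloneqq\{P\in H+\langle\TC\rangle\mid P\text{ is nonnegative on }G\}.
\]
The function $P\mapsto P\cdot\lambda$ is nonnegative on $Q$, so it attains its minimum at a rational point $P$.
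Set $G'\coloneqq P^\perp\cap G$, a face containing $F$.
If $L$ is a large multiple of a supporting class of $G$, then $P+L$ is a supporting class of $G'$.

Suppose that some $T\in\TC$ is vertical for $G'$.
Then $P+L-\varepsilon T$ is effective for some $\varepsilon>0$.
By Lemma \ref{lem:basic}(3), there is a nonnegative combination $N$ of members of $\TC$ such that $P'\coloneqq P-\varepsilon T-N$ is nonnegative on each successor in $G$ whose divisor lies in $\TC$.
On the other successors in $G$, the class $P'$ agrees with $H$.
So $P'\in Q$ and $P'\cdot\lambda<P\cdot\lambda$, a contradiction.
Hence $(G',\TC)$ is admissible, and $G'=G$ by minimality.
\end{proof}

By Claim \ref{claim:separate}, every class in $G\setminus F$ is nonzero on a member of $\TC$.
In particular, every successor in $G$ has type (b) with divisor in $\TC$.
Moreover, $\varphi_F(D)\to Y_G$ is finite, because the members of $\TC$ are disjoint from $D$.
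Thus $\dim\varphi_G(D)=\dim Z$.
Fix a general point $t\in\varphi_G(D)$.
For dimension reasons, the fiber $Z_t$ of $Z\to Y_G$ is finite.

\begin{claim}\label{claim:horizontal}
$E$ is horizontal for $G$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:horizontal}]
Suppose not.
Let $\SC$ be the set of exceptional divisors mapped into $Z$ by $\varphi_F$.
They are vertical for $G$.
We check the assumption of Lemma \ref{lem:basic}(5) for $G$.
Let $R\subseteq G$ be a blowup ray that is positive on some $E'\in\SC$.
If $R\subseteq F$, then $E_R\in\SC$ by Lemma \ref{lem:basic}(1).
Assume that $R\nsubseteq F$.

By Lemma \ref{lem:basic}(1), $E_R$ is vertical for $G$.
By the same lemma, it is trivial on every ray in $G$ whose exceptional divisor is horizontal.
Such rays span $\langle G\rangle$ modulo $\langle F\rangle$, and $E_R$ is not trivial on $G$.
So $E_R\notin F^\perp$.
By Proposition \ref{prop:center}(1), $E_R$ meets $\varphi_G^{-1}(t)$, and so this fiber contains a line of $R$.

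Take $T\in\TC$ with $T\cdot\beta_R\ne0$.
Since $T\ne E_R$, this number is positive.
Hence $T\cap E_R$ has a point over $t$.
A line $\ell$ of $R_T$ through this point lies over $t$, and it lies in $E_R$ because $E_R\cdot\beta_T=0$.
The set $E'\cap\psi_R^{-1}(\psi_R(\ell))$ is mapped by $\varphi_F$ into the finite set $Z_t$.
By Lemma \ref{lem:basic}(2),
\[
 \beta_T\equiv x\beta_R\pmod{\langle F\rangle}
\]
for some $x\in\RB$.
Intersecting with $H$ gives $x>0$, while intersecting with $T$ gives $x<0$.
So no such ray $R$ exists.

By Lemma \ref{lem:basic}(5), the fiber $\varphi_G^{-1}(t)$ lies in $\bigcup\SC$.
Thus the fiber of $Y_F\to Y_G$ over $t$ is finite, and $\dim Y_F=\dim Y_G$.
This is impossible, since the members of $\TC$ come from divisors on $Y_F$ that dominate $Y_G$.
\end{proof}

By Claim \ref{claim:horizontal}, $\dim Y_G=\dim Z$.
Let $E'\notin G^\perp$ be an exceptional divisor.
If $E'\notin F^\perp$, then it is horizontal for $G$ by Proposition \ref{prop:center}(1).
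Otherwise it is nonzero on a successor in $G$.
Then it is the divisor of that successor, or it is positive on it.
In both cases it is horizontal.
\end{proof}

\section{Divisors contracted to points}\label{sec:points}

Proposition \ref{prop:alternative}(2) does not lower the dimension when $Z$ is finite.
In this section we bound the rank directly in that situation.
We begin with a version for systems of \cite[Proposition 5]{Tsu06}.

\begin{lem}\label{lem:rankone}
Let $(\Sigma,V)$ be a system of dimension $d\ge3$.
If $\varphi_R(E_R)$ is finite for some blowup ray $R$, then $r\le3$.
\end{lem}

\begin{proof}
Write $T\coloneqq E_R$ and $\beta\coloneqq\beta_R$.
All curves in $T$ have class in $\RB\beta$.
If $T$ is horizontal for a face $F$, then $\dim F^\perp\le1$.
So it suffices to find such a face of dimension at most two.
Note that an exceptional divisor $E'\ne T$ meeting $T$ is positive on $\beta$.
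It is therefore ample on $\varphi_0(T)$, which has pure dimension $d-1\ge2$.

Let $R_1$ be a ray that is positive on $T$.
If it is fibering, we are done.
Otherwise let $E_1,\beta_1$ be its data.
Then $E_1\cdot\beta>0$, so $\beta+\beta_1$ is mobile.
The effective divisor $D_1\coloneqq T+(T\cdot\beta_1)E_1$ lies in $R_1^\perp$, so it is positive on some successor $F=R_1+R_2$ of $R_1$.

Suppose that $T$ is vertical for $F$.
Then so are $E_1$ and $D_1$.
Hence $R_2$ is a blowup ray, with data $E_2,\beta_2$.
A mobile class in $F$ is trivial on $D_1$, so it lies in $R_1$ and must be zero.
In particular $\beta\notin F$.
By Lemma \ref{lem:basic}(2), the curves in $E_1$ have class in $\langle\beta,\beta_1\rangle$.
So neither $T$ nor $E_1$ contains a line of $R_2$.

The divisors $E_1$ and $E_2$ meet.
This is clear if $E_1\cdot\beta_2>0$.
Otherwise $T\cdot\beta_2>0$, and both divisors are ample on $\varphi_0(T)$.
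Since $E_1$ contains no line of $R_2$, it follows that $E_1\cdot\beta_2>0$.
As $\beta_1+\beta_2$ is not mobile, we get $E_2\cdot\beta_1=0$.
Hence $E_2$ contains a line $\ell$ of $R_1$.

The variety $W\coloneqq\psi_{R_2}^{-1}(\psi_{R_2}(\ell))$ is contracted to a point by $\varphi_F$.
It contains curves of the two independent classes $\beta_1,\beta_2$, so $\dim\varphi_0(W)\ge2$.
Since $\ell$ meets $T$, the intersection $\varphi_0(W)\cap\varphi_0(T)$ contains a curve.
This gives $\beta\in F$, a contradiction.
\end{proof}

\begin{prop}\label{prop:points}
Let $(\Sigma,V)$ be a system of dimension $d\ge3$ that has a blowup ray.
For each blowup ray, choose data $(F,E,s,Z)$ as in Proposition \ref{prop:center}.
If $Z$ is finite for every blowup ray, then $r\le2d+1$.
\end{prop}

\begin{proof}
If $Z=Y_F$ for some ray, then $F=C$ and $r\le2s+1\le2d-1$.
So we may assume that $Z\ne Y_F$ for every ray.
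By Proposition \ref{prop:center}(4) and Lemma \ref{lem:rankone}, we may also assume that $s\ge2$ for every ray.

Fix the data $(F,E,s,Z)$ of one ray.
Since $\dim F\le2d-2$, it suffices to prove that $k\coloneqq r-\dim F$ is at most $3$.

As $Z$ is finite, all successors of $F$ have type (b).
By Lemma \ref{lem:restriction}, $(\Sigma,F^\perp)$ is a system of rank $k$ with only blowup rays.
We call it the \emph{quotient system}, and identify its faces with the faces of $C$ containing $F$.
Its exceptional divisors are disjoint from $E$, since otherwise $E$ would contain a line not contracted by $\varphi_F$.
In particular they are remote, and the face $G$ of Proposition \ref{prop:alternative}(2) is $C$.

Let $\SC$ be the set of exceptional divisors mapped into $Z$ by $\varphi_F$.
The divisor $N_\SC$ of Lemma \ref{lem:basic}(5) is nonzero, effective, and nonpositive on $F$.
So there are a ray $R_0\nsubseteq F$ and a divisor $S\in\SC$ with $S\cdot R_0>0$.
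If $R_0$ is fibering, then $S$ dominates $Y_{R_0}$.
Since $F^\perp$ is numerically trivial on $S$, we get $F^\perp\cap R_0^\perp=0$ and $k\le1$.
So we may assume that $R_0$ is a blowup ray, with data $E_0,\beta_0$.
By Lemma \ref{lem:basic}(2), the curves in $E_0$ have class in $\langle F,\beta_0\rangle$.

\begin{claim}\label{claim:plane}
Let $T$ be the exceptional divisor of a ray of the quotient system, and let $\beta\in C$ be the class of its lines.
If $T\cdot\beta_0\ne0$, then $\beta_0+\beta$ is mobile, and the curves in $T$ have class in $\langle F,\beta_0,\beta\rangle$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:plane}]
The divisor $T$ is a pullback from $Y_F$ and is disjoint from $E$.
So it is disjoint from $S$, whereas $E_0$ meets $S$.
Hence $T\ne E_0$ and $T\cdot\beta_0>0$.
If $E_0\cdot\beta=0$, then $E_0$ contains a line of class $\beta$.
Thus $\beta$ is a positive multiple of $\beta_0$ modulo $\langle F\rangle$, which contradicts $T\cdot\beta=-1$.
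So $E_0\cdot\beta>0$.
This gives the first assertion, and the second follows from Lemma \ref{lem:basic}(2).
\end{proof}

By Proposition \ref{prop:alternative}(2), a pair $(T,\beta)$ as in Claim \ref{claim:plane} exists.
Fix one, and let $F_1$ be the successor of $F$ containing $\beta$.
The divisor $S$ is positive on the mobile class $\beta_0+\beta$, and it is vertical for every proper face containing $F$.
By Lemma \ref{lem:basic}(4),
\begin{equation}\label{eq:interior}
 \beta_0\notin\langle G\rangle\quad\text{for every proper face }G\supseteq F_1.
\end{equation}

\smallskip
\emph{Case 1: $\varphi_{F_1}(T)$ is finite.}
If $\dim Y_F\ge3$, then $k\le3$ by Lemma \ref{lem:rankone} for the quotient system.
Otherwise $\dim Y_F=2$.
We use that $s\ge2$ for the ray of $\beta$ in the original system.
By Proposition \ref{prop:center}(4), there is a blowup ray $R'$, with data $E',\beta'$, such that $T\cdot\beta'>0$ and $E'\cdot\beta=0$.
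Then $E'$ contains a line $\ell$ of class $\beta$.
The variety $\psi_{R'}^{-1}(\psi_{R'}(\ell))$ contains curves on which $T\in F^\perp$ has opposite signs.
So its image in $Y_F$ has dimension two, and $E'$ dominates $Y_F$.
By Lemma \ref{lem:basic}(2), the curves in $E'$ have class in $\langle F,\beta,\beta'\rangle$.
Hence $k\le2$.

\smallskip
\emph{Case 2: $\dim\varphi_{F_1}(T)>0$.}
Let $G\supseteq F_1$ be a proper face.
By \eqref{eq:interior}, $\varphi_F(E_0)\to Y_G$ is finite.
Since $T$ is a pullback from $Y_F$ that contains no component of $E_0$, we have
\[
 \dim\varphi_G(T)=\dim\varphi_G(T\cap E_0)<\dim\varphi_F(E_0)\le\dim Y_G.
\]
So $T$ is vertical for every proper face containing $F_1$.

Apply Proposition \ref{prop:center} to the quotient system and its ray given by $F_1$.
Let $\tilde F,\tilde s,\tilde Z$ be the resulting data.
Suppose that $\tilde s\ge2$.
Then the quotient system has a ray, with exceptional divisor $T'$ and lines of class $\beta'$, such that $T\cdot\beta'>0$ and $T'\cdot\beta=0$.
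Moreover, $F_1$ and $\beta'$ lie in a common proper face.
The divisor $T'$ is a pullback from $Y_{F_1}$, and it meets a component of $T$ without containing it.
So $T'$ is positive on a curve in $T$.
By Claim \ref{claim:plane} for $T$, this forces $T'\cdot\beta_0\ne0$.
Now $T'$ contains a line of class $\beta$, so Claim \ref{claim:plane} for $T'$ gives $\beta\in\langle F,\beta_0,\beta'\rangle$.
Since $\beta$ and $\beta'$ are independent modulo $\langle F\rangle$, we get $\beta_0\in\langle F,\beta,\beta'\rangle$.
This contradicts \eqref{eq:interior}.

Thus $\tilde s=1$ and $\tilde Z=\varphi_{\tilde F}(T)$.
If $\tilde Z=Y_{\tilde F}$, then $T$ is horizontal for $\tilde F$, so $\tilde F=C$ and $k\le2\tilde s+1=3$.
Otherwise $\dim\tilde Z>0$ and $\dim\tilde F-\dim F\le2$.
Case (2) of Proposition \ref{prop:alternative} would give a proper face for which $T$ is horizontal.
So case (1) holds, and $\tilde F^\perp$ restricts to a system of the same rank on a component of $T$.
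The classes of curves in $T$ are multiples of $\beta_0$ modulo $\langle\tilde F\rangle$, so this rank is at most one.
Hence $k\le3$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Set $b(0)\coloneqq0$.
The function $b$ satisfies
\begin{equation}\label{eq:b}
 b(c)+b(c')\le b(c+c'),\qquad b(c)>2c+1\quad\text{for }c\ge2.
\end{equation}

\begin{thm}\label{thm:system}
Let $(\Sigma,V)$ be a system of dimension $d$ and rank $r$.
\begin{enumerate}
 \item We have $r\le b(d)$.
 \item If $d\ge2$ and $r=b(d)$, then some exceptional divisor has a component $D$ such that the classes of the curves in $D$ span a subspace of codimension at least $4$ in $V_\RB^*$.
\end{enumerate}
\end{thm}

\begin{proof}
We argue by induction on $d$.
The case $d\le1$ is clear.
For $d=2$, part (1) is Proposition \ref{prop:surface}, and (2) holds because the curves in $E_R$ have class in $R$.

Let $d\ge3$.
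Suppose first that all rays are fibering.
For any ray $R$, Lemma \ref{lem:restriction} shows that $(\Sigma,R^\perp)$ is a system of smaller dimension with only fibering rays.
Repeating this, we get $r\le d<b(d)$.

So we may assume that there is a blowup ray.
By Proposition \ref{prop:points} and \eqref{eq:b}, either $r<b(d)$, or there are data $(F,E,s,Z)$ as in Proposition \ref{prop:center} with $\dim Z>0$.
In the latter case set $c\coloneqq d-\dim Z$.
Then $2\le s+1\le c<d$ and $\dim F\le2c-1$.

If $Z=Y_F$, apply Lemma \ref{lem:splitting}(1) to $F$; this is allowed by Proposition \ref{prop:center}(1).
If $Z\ne Y_F$ and there is no remote divisor, apply Proposition \ref{prop:alternative}(1).
In both cases we obtain a system of dimension $d-c$ and rank $r-\dim F$.
Hence
\[
 r\le2c-1+b(d-c)<b(d).
\]

In the remaining case, Proposition \ref{prop:alternative}(2) gives a face $G$ to which Lemma \ref{lem:splitting} applies.
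The two resulting systems have dimensions $d-c$ and $c$, both less than $d$.
So
\[
 r\le b(d-c)+b(c)\le b(d).
\]
This proves (1).

If $r=b(d)$, then we are in this last case, and $(\Sigma,G^\perp)$ has rank $b(d-c)$.
Its exceptional divisors are exceptional divisors of $(\Sigma,V)$.
So (2) follows by induction if $d-c\ge2$.
If $d-c=1$, take a component $D$ of $E$ that maps onto a curve in $Y_F$.
The curves in $D$ span a subspace of dimension at most $\dim F+1\le2d-2$.
By \eqref{eq:b}, its codimension is at least $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
A numerically trivial divisor on $X$ is semiample, hence torsion.
So $(X,\Pic(X)\otimes\QB)$ satisfies (S1) and (S2).
It satisfies (S3), because its exceptional divisors are prime and covered by their lines.
This system has dimension $n$ and rank $\rho(X)$, and Theorem \ref{thm:system}(1) applies.
\end{proof}

For the equality case we need the following part of Casagrande's theorem.

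\begin{thm}[{\cite[Theorem 1.1]{Cas12}}]\label{thm:casagrande}
Let $X$ be a Fano manifold containing a prime divisor whose curves span a subspace of codimension at least $4$ in $N_1(X)$.
Then $X\cong S\times T$, where $S$ is a del Pezzo surface.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The cone of curves of a Fano manifold is rational polyhedral, and its nef divisors are semiample.
So (1) follows from Theorem \ref{thm:general}.

The products listed in (2) have Picard number $b(n)$.
Conversely, assume that $\rho(X)=b(n)$.
We argue by induction on $n$, the case $n\le1$ being clear.
For $n\ge2$, Theorems \ref{thm:system}(2) and \ref{thm:casagrande} give $X\cong S\times T$, where $S$ is a del Pezzo surface and $T$ is a Fano manifold.

If $T\to T'$ is a birational elementary contraction, then so is $S\times T\to S\times T'$.
The latter is a smooth blowdown, and hence so is the former.
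Thus $T$ satisfies the assumption of the theorem, and
\[
 b(n)=\rho(S)+\rho(T)\le9+b(n-2)=b(n).
\]
Therefore $S$ has degree one and $\rho(T)=b(n-2)$.
The induction hypothesis applied to $T$ completes the proof.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[And85]{And85}
T.~Ando, \emph{On extremal rays of the higher-dimensional varieties}, Invent. Math. \textbf{81} (1985), 347--357.

\bibitem[AN14]{AN14}
B.~Assarf and B.~Nill, \emph{A bound for the splitting of smooth Fano polytopes with many vertices}, arXiv:1409.7303.

\bibitem[Cas06]{Cas06}
C.~Casagrande, \emph{The number of vertices of a Fano polytope}, Ann. Inst. Fourier (Grenoble) \textbf{56} (2006), 121--130.

\bibitem[Cas12]{Cas12}
C.~Casagrande, \emph{On the Picard number of divisors in Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{45} (2012), 363--403.

\bibitem[Cas24]{Cas24}
C.~Casagrande, \emph{Fano 4-folds with $b_2>12$ are products of surfaces}, Invent. Math. \textbf{236} (2024), 1--16.

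\bibitem[Cas25]{Cas25}
C.~Casagrande, \emph{Towards the classification of Fano 4-folds with $b_2\ge7$}, arXiv:2508.21207.

\bibitem[Deb03]{Deb03}
O.~Debarre, \emph{Fano varieties}, Higher dimensional varieties and rational points (Budapest, 2001), Bolyai Soc. Math. Stud., vol.~12, Springer, 2003, pp.~93--132.

\bibitem[HN26]{HN26}
Z.~He and B.~Nill, \emph{Gorenstein toric Fano $d$-varieties have Picard ranks at most $2d$}, arXiv:2611.21074.

\bibitem[KMM92]{KMM92}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[Mas26]{Mas26}
Y.~Masamura, \emph{Fano blowups of Grassmannians along sub-Grassmannians}, arXiv:2611.19973.

\bibitem[MY26]{MY26}
Y.~Masamura and T.~Yoshida, \emph{A construction of smooth varieties admitting small contractions}, arXiv:2601.13527.

\bibitem[MM81]{MM81}
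S.~Mori and S.~Mukai, \emph{Classification of Fano 3-folds with $B_2\ge2$}, Manuscripta Math. \textbf{36} (1981/82), 147--162; erratum, \textbf{110} (2003), 407.

\bibitem[Nik93]{Nik93}
V.~V.~Nikulin, \emph{On the Picard number of Fano 3-folds with terminal singularities}, arXiv:alg-geom/9311007.

\bibitem[Nik03]{Nik03}
V.~V.~Nikulin, \emph{On algebraic varieties with finite polyhedral Mori cone}, arXiv:math/0305040.

\bibitem[OAI26]{OAI26}
OpenAI, \emph{The generalized Mukai conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Sec26]{Sec26}
S.~A.~Secci, \emph{The blow-up of the cubic fourfold along eight planes is Fano}, arXiv:2610.25532.

\bibitem[Tsu06]{Tsu06}
T.~Tsukioka, \emph{Classification of Fano manifolds containing a negative divisor isomorphic to projective space}, Geom. Dedicata \textbf{123} (2006), 179--186.

\bibitem[Wi\'s91]{Wis91}
J.~A.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. \textbf{417} (1991), 141--157.

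\end{thebibliography}

\end{document}
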